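\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage{mathtools,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sT}{\mathsf T}

\title[Non-arithmeticity of Poincar\'e determinants]{Non-arithmeticity of Poincar\'e determinants and entropy rigidity in quarter-pinched curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

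\begin{document}

\begin{abstract}
Consider a closed manifold of dimension at least three whose curvature is negative, strictly $1/4$-pinched and nonconstant. We prove that the logarithms of the unstable Poincar\'e determinants of its closed geodesics generate a dense subgroup of $\R$, even after the periods of an arbitrary smooth function are subtracted. Hence the Liouville measure is not the equilibrium state of any smooth potential. In particular, Katok's entropy conjecture holds for all strictly $1/4$-pinched metrics. A lattice constraint on the periods forces a discrepancy between stable and unstable leaves to vanish. We linearize this identity and show that, unless the stable bundle is smooth, it satisfies no linear relation of the resulting kind. The proof extends to a class of contact Anosov flows.
\end{abstract}

\maketitle

\section{Introduction}

On a closed surface of negative curvature, the Liouville measure has maximal entropy for the geodesic flow only if the curvature is constant. This was proved by Katok \cite{Ka}. His entropy conjecture predicts that in every dimension the Liouville measure has maximal entropy only for locally symmetric metrics.

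The conjecture can be read as a statement about periods. Let $M$ be a closed connected $C^\infty$ Riemannian manifold of negative curvature. Let $\phi_t$ be its geodesic flow on the unit tangent bundle $SM$, with stable and unstable bundles $E^s$ and $E^u$. For a closed orbit $\gamma$ of length $\ell(\gamma)$, set
\[
J(\gamma):=\log\bigl|\det\bigl(D\phi_{\ell(\gamma)}|_{E^u}\bigr)\bigr|.
\]
For example, $J=(\dim M-1)\,\ell$ in curvature $-1$. The Liouville measure has maximal entropy exactly when $J$ is a constant multiple of $\ell$. Thus the conjecture says that the vectors $(\ell(\gamma),J(\gamma))$ span $\R^2$ unless $M$ is locally symmetric.

We say that $M$ is \emph{strictly $1/4$-pinched} if, after rescaling the metric, its sectional curvatures lie in $(-4,-1]$. For such manifolds we prove the conjecture in two stronger forms.

\begin{theorem}\label{m1}
Let $M$ be a closed strictly $1/4$-pinched manifold of dimension at least $3$ whose curvature is not constant. Then:
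\begin{enumerate}
\item the vectors $(\ell(\gamma),J(\gamma))$ generate a dense subgroup of $\R^2$;
\item the Liouville measure is not the equilibrium state of any function in $C^\infty(SM)$. In particular, its entropy is strictly smaller than the topological entropy.
\end{enumerate}
\end{theorem}

Both assertions come from a single scalar statement.

\begin{theorem}\label{m2}
Let $M$ be as in Theorem \ref{m1}. For every $F\in C^\infty(SM)$, the numbers $J(\gamma)-\int_\gamma F$ generate a dense subgroup of $\R$.
\end{theorem}

Katok's argument is conformal, and in higher dimension it applies to metrics conformal to a locally symmetric one. Foulon \cite{Fo01} extended the surface case to contact Anosov flows in dimension three, and De Simoi--Leguil--Vinhage--Yang \cite{DLVY} to volume preserving ones. In higher dimension, Flaminio \cite{Fl} proved the conjecture along deformations of a real hyperbolic metric, and Humbert \cite{Hu} proved it near real and complex hyperbolic metrics. Under the stronger hypothesis that horospheres have constant mean curvature, local symmetry follows from Foulon--Labourie \cite{FL}, Benoist--Foulon--Labourie \cite{BFL} and Besson--Courtois--Gallot \cite{BCG}.

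We know of no published result that covers all metrics in a fixed pinching range. Theorem \ref{m1} applies, for instance, to every strictly $1/4$-pinched metric on the manifolds of Gromov--Thurston \cite{GT}, which carry no metric of constant curvature. We do not treat the conjecture without pinching. On the other hand, Theorem \ref{m2} goes beyond the statement of the conjecture, which only rules out the vanishing of all the numbers $J(\gamma)-\int_\gamma F$ for a constant $F$.

Our method adapts the proof by Oh and Sarkar \cite{OS} of Benoist's non-arithmeticity theorem for Jordan spectra. They use Liv\v{s}ic theory to turn a lattice constraint into the local constancy of a two-branch discrepancy. They compute its derivative as a Lie bracket, and conclude because the limit set lies in no smooth hypersurface.

Here the discrepancy is a determinant formed from an unstable leaf and a stable leaf. The role of the bracket is played by a trace pairing between the Hessian of a deformation of the unstable leaf and the slope of $E^s$. The role of the limit set is played by the graph of $E^s$ over an unstable leaf. We show that, unless $E^s$ is smooth, this graph lies in no smooth field of affine hyperplanes. Since the foliations are not smooth, the discrepancy cannot be differentiated repeatedly, and we take finite differences instead. Nondegeneracy of the graph then improves the regularity of the unstable foliation by a fixed amount, as many times as we wish.

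Two further ideas are borrowed. The description of $E^s$ by a template defined modulo polynomials comes from Tsujii--Zhang \cite{TZ}; see also Eskin--Potrie--Zhang \cite{EPZ}. The use of the sphere at infinity to exclude invariant subbundles follows Foulon \cite{Fo94} and Butler \cite{Bu}.

The Riemannian metric enters only at the last step. Call a contact Anosov flow \emph{pinched} if, after a constant rescaling of time, there are $C\ge1$ and $1\le\beta<2$ with
\begin{equation}\label{eq:rates}
C^{-1}e^{t}|w|\le |D\phi_tw|\le Ce^{\beta t}|w|\qquad(w\in E^u,\ t\ge0).
\end{equation}
Call it \emph{reversible} if a $C^\infty$ diffeomorphism conjugates $\phi_t$ to $\phi_{-t}$.

\begin{theorem}\label{m3}
Let $\phi_t$ be a pinched $C^\infty$ contact Anosov flow on a closed manifold $N$. Assume that it is topologically orbit equivalent to the geodesic flow of a closed negatively curved manifold of dimension at least $3$. Suppose that there are $F\in C^\infty(N)$ and $c\ge0$ such that
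\begin{equation}\label{eq:lattice}
J(\gamma)-\int_\gamma F\in c\Z\qquad\text{for every closed orbit }\gamma.
\end{equation}
Then at least one of $E^s$ and $E^u$ is $C^\infty$. If the flow is reversible, both are.
\end{theorem}

In the reversible case, \cite{BFL} then identifies the flow with the geodesic flow of a locally symmetric space, up to finite covers and a time change given by a closed one-form. This extends Foulon's entropy rigidity theorem to these contact flows in higher dimension.

\section{Preliminaries}

Until Section \ref{sec:conclusion}, $\phi_t$ is a flow as in the first two sentences of Theorem \ref{m3}, normalized by \eqref{eq:rates}. Write $\dim N=2m+1$, so that $m\ge2$. Let $\vartheta$ be the contact form and $\omega=d\vartheta$. Then $\ker\vartheta=E^u\oplus E^s$, and both summands are Lagrangian. They are therefore dual to each other, and $E^s$ satisfies \eqref{eq:rates} for $\phi_{-t}$.

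We write $W^u$ and $W^s$ for the strong foliations. The flow preserves a volume, so every weak stable or unstable leaf is dense. Moreover, the set $\cZ$ of points whose forward and backward orbits are both dense is dense. We refer to \cite{FH} for these standard facts. A function is \emph{uniformly smooth} along a foliation if its leafwise derivatives of every order are bounded.

We use three known results. The first and the third depend on the inequality $\beta<2$.

\begin{lemma}[\cite{Ha}]\label{lem:C1}
There is $\kappa\in(0,1)$ such that $E^u$ and $E^s$ are of class $C^{1+\kappa}$.
\end{lemma}

\begin{lemma}[Journ\'e \cite{Jo}]\label{lem:journe}
Consider two complementary continuous foliations with uniformly smooth leaves. Let $s>1$ be a non-integer or $\infty$. A function which is uniformly $C^s$ along both foliations is $C^s$.
\end{lemma}

\begin{lemma}[Affine charts \cite{Sa,KS}]\label{lem:affine}
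There are $C^\infty$ diffeomorphisms $\psi_z:E^u_z\to W^u(z)$, depending continuously on $z$ in the $C^\infty$ topology, such that
\[
\psi_z(0)=z,\qquad D\psi_z(0)=\mathrm{id},\qquad \phi_t\circ\psi_z=\psi_{\phi_tz}\circ D\phi_t.
\]
For $z'\in W^u(z)$, the map $\psi_{z'}^{-1}\circ\psi_z$ is affine.
\end{lemma}

Thus each unstable leaf is an affine space, and polynomial tensor fields on it make sense. We denote its flat connection by $\nabla$.

\begin{definition}[Linear holonomies]
For $z'\in W^u(z)$, let $H^u_{z,z'}:E^u_z\to E^u_{z'}$ be parallel transport for $\nabla$. For $z'\in W^s(z)$, let $H^s_{z,z'}:E^u_z\to E^u_{z'}$ be the derivative of the holonomy from $W^u(z)$ to $W^u(z')$ along weak stable leaves.
\end{definition}

These maps are continuous and commute with $D\phi_t$. In a $C^1$ local frame of $E^u$, they differ from the identity by $O(d(z,z'))$ for nearby points of a local leaf. For $H^s$ this holds because $E^s$ is $C^1$, so that $H^s$ solves a linear differential equation with bounded coefficients along the leaf.

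Finally, let $Y$ be the universal cover of the negatively curved manifold in Theorem \ref{m3}. As $m\ge2$, the orbit equivalence identifies the universal cover $\widetilde N$ with $SY$. The forward endpoint maps each strong unstable leaf of $\widetilde N$ homeomorphically onto $\partial Y-\{\xi\}$, where $\xi$ is the backward endpoint of the leaf. Every point $\xi$ of the sphere $\partial Y$ occurs. The transition maps between these charts are the weak stable holonomies.

\section{The template of the stable bundle}

Two Lagrangian complements of $E^u$ in $\ker\vartheta$ differ by a symmetric map $(E^u)^*\to E^u$, that is, by an element of $\Sym^2E^u$. Fix a $C^\infty$ Lagrangian complement $\cV$, for instance a smooth approximation of $E^s$, and set
\[
T:=E^s-\cV.
\]
This is a $C^{1+\kappa}$ section of $\Sym^2E^u$. We first remove a smooth part of $T$, so that what remains is invariant up to polynomials. Tensor fields on $W^u(z)$ are always read in the chart $\psi_z$.

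\begin{lemma}[Template]\label{lem:template}
There are continuous maps $\sT_z:E^u_z\to\Sym^2E^u_z$, depending continuously on $z$, such that:
\begin{enumerate}
\item $T-\sT_z$ is smooth, and depends continuously on $z$ in the $C^\infty$ topology;
\item $\phi_{t*}\sT_z-\sT_{\phi_tz}$ is a polynomial of degree at most $3$;
\item for $z'\in W^u(z)$, the field $\sT_z-\sT_{z'}$ is a polynomial of degree at most $3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\tau_t:=\phi_{t*}\cV-\cV$. This section of $\Sym^2E^u$ is uniformly smooth along $W^u$ for bounded $t$, and
\[
\phi_{t*}T=T-\tau_t,\qquad \tau_{t+s}=\tau_t+\phi_{t*}\tau_s.
\]
By \eqref{eq:rates}, for $0\le s\le 1$ and $t\ge0$ we have
\[
|\nabla^k\phi_{t*}\tau_s|\le C_ke^{(2\beta-k)t}.
\]
Since $2\beta<4$, the fields $\nabla^4\tau_t$ converge uniformly as $t\to\infty$, together with all their leafwise derivatives. Their limit $\Theta$ satisfies $\Theta=\nabla^4\tau_t+\phi_{t*}\Theta$.

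On $W^u(z)$, subtract from $\tau_t$ its cubic Taylor polynomial at $z$, and let $t\to\infty$. The limit $\tau^z$ is smooth and satisfies $\nabla^4\tau^z=\Theta$. Set $\sT_z:=T-\tau^z$. Then (1) holds, and the differences in (2) and (3) are smooth with vanishing fourth derivative.
\end{proof}

\begin{definition}[Relations]
Let $\mathcal P_K(z)$ be the space of polynomial maps $\alpha:E^u_z\to\Sym^2(E^u_z)^*$ of degree at most $K$. We call $\alpha\in\mathcal P_K(z)$ a \emph{relation} if the function $\langle\alpha,\sT_z\rangle$ is a polynomial of degree at most $K+3$ on $E^u_z$. Let $R_K(z)$ be the space of these relations, and set
\[
\cN(z):=\bigcup_{K\ge0}\{\alpha(0):\alpha\in R_K(z)\}\subset\Sym^2(E^u_z)^*.
\]
\end{definition}

The union is increasing, so $\cN(z)$ is a linear subspace.

\begin{lemma}\label{lem:coercive}
For each $K$, the spaces $R_K(z)$ form a continuous flow-invariant vector bundle over $N$. There are $r_K,C_K>0$ such that
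\[
\dist\bigl(\alpha,R_K(z)\bigr)\le C_K\sup_{|x|\le r_K}\bigl|\langle\alpha,\sT_z\rangle(x)-f(x)\bigr|
\]
for all $z\in N$, all $\alpha\in\mathcal P_K(z)$ and all polynomials $f$ of degree at most $K+3$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:template}, relations are preserved by the flow and by a change of base point within an unstable leaf. A limit of relations is a relation. Hence the set where $\dim R_K$ is maximal is closed and is a union of weak unstable leaves. It is therefore all of $N$, and $R_K$ is a continuous bundle.

For $r>0$, consider the distance in $C^0(\{|x|\le r\})$ from $\langle\alpha,\sT_z\rangle$ to the polynomials of degree at most $K+3$. This is a seminorm on $\mathcal P_K(z)$ which depends continuously on $z$. Its kernel contains $R_K(z)$ and decreases as $r$ increases. For a given $z$ it equals $R_K(z)$ when $r$ is large, and then the same holds at nearby points, by semicontinuity of the dimension. Compactness of $N$ gives a uniform radius, and then a uniform constant.
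\end{proof}

The next lemma says that an approximate relation with smooth coefficients is close to a true one. We write $W^u_r(z)$ for the ball of radius $r$ in $W^u(z)$.

\begin{lemma}[Approximate relations]\label{lem:approx}
Given $r>0$ and $0<\epsilon<1$, there are $k$ and $C$ with the following property. Let $\alpha$ be a field of quadratic forms on $W^u_r(z)$, and let $f$ be a function on $W^u_r(z)$. Suppose that
\[
\|\alpha\|_{C^k},\ \|f\|_{C^k}\le A,\qquad |\langle\alpha,T\rangle-f|\le\eta\quad\text{on }W^u_r(z).
\]
Then
\[
\dist\bigl(\alpha(z),\cN(z)\bigr)\le C\eta^{1-\epsilon}A^{\epsilon}.
\]
\end{lemma}

\begin{proof}
Fix an integer $k\ge4/\epsilon$ and put $K=k-1$. By homogeneity we may take $A=1$, and we may assume that $\eta>0$ is small. By Lemma \ref{lem:template}(1), we may replace $T$ by $\sT_z$, at the cost of changing $f$ by a function of bounded $C^k$ norm.

Let $\alpha_0$ and $f_0$ be the Taylor polynomials of degree $K$ of $\alpha$ and $f$ at $z$. Define $t$ by $e^{-kt}=\eta$. The preimage under $D\phi_t$ of the ball of radius $r_K$ in $E^u_{\phi_tz}$ has diameter $O(e^{-t})$. On this preimage,
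\[
|\langle\alpha_0,\sT_z\rangle-f_0|\le C(\eta+e^{-kt})=2C\eta.
\]

Now push forward by $\phi_t$. The pairing is invariant. By Lemma \ref{lem:template}(2), the function $\langle\phi_{t*}\alpha_0,\sT_{\phi_tz}\rangle$ is therefore within $2C\eta$ of a polynomial of degree at most $K+3$ on the ball of radius $r_K$. Lemma \ref{lem:coercive} gives an element of $R_K(\phi_tz)$ at distance $O(\eta)$ from $\phi_{t*}\alpha_0$.

Pull this element back to $z$ and evaluate at the origin. This multiplies the error by at most $Ce^{2\beta t}\le C\eta^{-4/k}\le C\eta^{-\epsilon}$.
\end{proof}

\section{The Jacobian discrepancy and the nondegeneracy condition}

In this section, we express the lattice constraint \eqref{eq:lattice} as an identity between stable and unstable leaves, and linearize it. We then prove that the absence of relations forces $E^u$ to be smooth.

\subsection{The Jacobian discrepancy}

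Fix $z_0\in N$ and a small smooth hypersurface $\Sigma$ through $z_0$, transverse to the flow. Choose Darboux coordinates $(x,y)\in\R^m\times\R^m$ for $\omega|_\Sigma$, centered at $z_0$. We arrange that the weak unstable and weak stable leaves of $z_0$ cut $\Sigma$ tangentially to the $x$-plane and the $y$-plane respectively.

The weak leaves then cut $\Sigma$ in graphs
\[
y=a(x)\quad\text{(unstable)},\qquad x=b(y)\quad\text{(stable)}.
\]
These graphs are Lagrangian and have small slopes. Thus $Da$ and $Db$ are small symmetric matrices.

\begin{definition}[Jacobian discrepancy]
Given two such graphs and functions $p(x)$ and $q(y)$ on them, set
\[
\cD\bigl((a,p),(b,q)\bigr):=p(x)+q(y)+\log\det\bigl(I-Da(x)\,Db(y)\bigr),
\]
where $(x,y)$ is the intersection point of the graphs.
\end{definition}

Up to a constant, $\cD$ is the logarithm of the symplectic volume spanned by the coordinate $m$-vectors of the two graphs, weighted by $e^p$ and $e^q$. Its alternating sum over two unstable and two stable leaves is our analogue of the two-branch discrepancy of \cite{OS}.

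\begin{lemma}\label{lem:livsic}
Assume \eqref{eq:lattice}. There are continuous functions $p$ and $q$ near $z_0$ in $\Sigma$, uniformly smooth along the unstable and the stable graphs respectively, such that
\begin{equation}\label{eq:zero}
\cD\bigl((a,p),(b,q)\bigr)=0
\end{equation}
for every unstable graph $a$ and every stable graph $b$.
\end{lemma}

\begin{proof}
Let $U_0$ and $S_0$ be the unit $m$-vectors of $E^u$ and $E^s$ for a smooth metric on $N$, defined up to sign. Define $j^u$ by $|D\phi_tU_0|=\exp\int_0^tj^u$, and define $j^s$ in the same way from $S_0$. These functions are H\"older. They are uniformly smooth along the weak unstable and weak stable leaves respectively.

The periods of $j^u-F$ lie in $c\Z$. By the Liv\v{s}ic theorem \cite{Li}, there is a continuous map $\rho:N\to\R/c\Z$ with
\[
\rho\circ\phi_t-\rho=\int_0^t(j^u-F)\pmod{c\Z}.
\]
For $z'\in W^u(z)$ this gives
\[
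\rho(z')-\rho(z)=\int_{-\infty}^0\bigl[(j^u-F)(\phi_tz')-(j^u-F)(\phi_tz)\bigr]\,dt\pmod{c\Z}.
\]
In the charts of Lemma \ref{lem:affine}, the backward flow is a linear contraction, so we may differentiate under the integral any number of times. Hence local lifts of $\rho$ are uniformly smooth along weak unstable leaves.

Put $\sigma:=\log|\omega^m(U_0\wedge S_0)|$. Since $\omega$ is invariant, $\sigma\circ\phi_t-\sigma=-\int_0^t(j^u+j^s)$. Therefore $\rho':=\rho+\sigma$ satisfies
\[
\rho'\circ\phi_t-\rho'=-\int_0^t(j^s+F)\pmod{c\Z}.
\]
The same argument, with time reversed, shows that local lifts of $\rho'$ are uniformly smooth along weak stable leaves.

Choose a lift of $\rho$ near $z_0$, and set $U=e^\rho U_0$ and $S=e^{-\rho-\sigma}S_0$. Then $|\omega^m(U\wedge S)|=1$. Project $U$ and $S$ to $T\Sigma$ along the flow, and write them as $\pm e^p$ and $\pm e^q$ times the coordinate $m$-vectors of the graphs. This gives \eqref{eq:zero}, after a constant is added to $p$.
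\end{proof}

\begin{lemma}[Derivative of the discrepancy]\label{lem:derivative}
The derivative of $\cD$ with respect to $(a,p)$, in the direction $(w,\pi)$, is
\[
\pi(x)-\tr\bigl(Dw(x)\,T_\Sigma\bigr)+\Lambda\cdot w(x),\qquad T_\Sigma:=Db\,(I-Da\,Db)^{-1}.
\]
Here everything is evaluated at the intersection point, and the vector $\Lambda\in\R^m$ does not depend on $(w,\pi)$.
\end{lemma}

\begin{proof}
The displacement of the intersection point satisfies $\delta y=w+Da\,\delta x$ and $\delta x=Db\,\delta y$. Hence
\begin{equation}\label{eq:move}
\delta x=T_\Sigma\, w(x),\qquad \delta y=w(x)+Da\,T_\Sigma\, w(x).
\end{equation}
Its contribution to the derivative is thus a linear function of $w(x)$. The remaining terms are $\pi(x)$ and $-\tr\bigl((I-Da\,Db)^{-1}Dw\,Db\bigr)$.
\end{proof}

\begin{remark}\label{rem:same}
By \eqref{eq:move}, the symmetric matrix $T_\Sigma$ is the difference between the stable tangent plane and the $y$-plane, both viewed as complements of the unstable tangent plane. Sliding an unstable graph along the flow onto a strong unstable disc is a uniformly smooth operation. It carries the $y$-plane to a Lagrangian complement of $E^u$ which is uniformly smooth along the disc. So $T_\Sigma$ agrees with $\pm T$ up to a uniformly smooth tensor field, and Lemma \ref{lem:approx} applies to $T_\Sigma$ as well.
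\end{remark}

\subsection{The nondegeneracy condition}

\begin{definition}[Nondegeneracy condition]
The flow satisfies the \emph{nondegeneracy condition} if $\cN(z)=0$ for every $z\in N$.
\end{definition}

\begin{proposition}[Smoothness criterion]\label{prop:criterion}
If \eqref{eq:lattice} and the nondegeneracy condition hold, then $E^u$ is $C^\infty$.
\end{proposition}

\begin{proof}
Let $B\subset\R^m$ be a small open ball centered at $0$. For $\xi\in B$, let $a_\xi$ be the unstable graph with $a_\xi(0)=\xi$. With $p$ as in Lemma \ref{lem:livsic}, put
\[
p_\xi(x):=p(x,a_\xi(x)),\qquad \Psi(\xi):=(a_\xi,p_\xi).
\]
As functions of $x\in B$, the $\Psi(\xi)$ are bounded in every $C^k$ norm.

For a non-integer $s>1$, we say that $(\mathrm P_s)$ holds if $\Psi$ is a $C^s$ map from $B'$ to $C^k(B')$, for every $k$ and every closed ball $B'\subset B$ centered at $0$. We shall prove $(\mathrm P_s)$ for all $s$. Constants below may depend on $B'$ and $s$.

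\smallskip
\noindent\emph{Step 1: starting the induction.}
Let $\Delta_h^n$ denote the $n$th difference in $\xi$ with step $h\in\R^m$. Suppose that $1<s_0<n$, and that on every $B'\times B'$ we have, for small $h$,
\begin{equation}\label{eq:diff}
|\Delta_h^n\Psi(\xi)(x)|\le C|h|^{s_0}.
\end{equation}
Interpolation between $C^0$ and $C^K$ gives
\[
\|\Delta^n_h\Psi(\xi)\|_{C^k(B')}\le C_K|h|^{s_0(1-k/K)}\qquad\text{for every }K>k.
\]
By the description of H\"older spaces through finite differences, $(\mathrm P_s)$ then holds for all non-integers $s\in(1,s_0)$.

By Lemma \ref{lem:C1}, the slopes $Da$ and $Db$ are $C^{1+\kappa}$ functions on $\Sigma$. Hence \eqref{eq:zero} shows that $p$ is uniformly $C^{1+\kappa}$ along the stable graphs. By Lemma \ref{lem:journe}, $p$ is $C^{1+\kappa}$ on $\Sigma$. The map $(\xi,x)\mapsto(x,a_\xi(x))$ is a $C^{1+\kappa}$ foliation chart, and in particular the matrix $\partial_\xi a_\xi(x)$ is invertible. So \eqref{eq:diff} holds with $n=2$ and $s_0=1+\kappa$, and $(\mathrm P_s)$ holds for some $s>1$.

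It remains to show that $(\mathrm P_s)$ implies \eqref{eq:diff} with $s_0=s+\frac12$ and some $n>s_0$. Assume $(\mathrm P_s)$, and fix an integer $n>s+1$.

\smallskip
\noindent\emph{Step 2: linearizing the identity.}
Fix $\xi$ and $x$, and let $(b,q)$ be the data of the stable graph through $(x,a_\xi(x))$. We regard $\cD$ as a function of its first argument alone, and let $\mathcal L$ be its differential at $\Psi(\xi)$. This function is of class $C^n$ near $\Psi(\xi)$ in the space of $C^{n+1}$ pairs, with bounds independent of $\xi$ and $x$.

Let $\Pi$ be the Taylor polynomial of $\Psi$ at $\xi$ of degree $\lfloor s\rfloor$. For $0\le j\le n$, the remainder $\Psi-\Pi$ at $\xi+jh$ is $O(|h|^s)$ in $C^{n+1}$. The differential of $\cD$ at $\Pi(\xi+jh)$ is $\mathcal L+O(|h|)$. Since $2s\ge s+1$, the identity \eqref{eq:zero} gives
\[
0=\cD\bigl(\Pi(\xi+jh)\bigr)+\mathcal L\bigl((\Psi-\Pi)(\xi+jh)\bigr)+O(|h|^{s+1}).
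\]
Take the $n$th difference in $j$. The first term contributes $O(|h|^n)$, because $\cD\circ\Pi$ is $C^n$. Also $\Delta_h^n\Pi=0$. Writing $(w,\pi):=\Delta_h^n\Psi(\xi)$, we obtain from Lemma \ref{lem:derivative}
\begin{equation}\label{eq:lin}
\pi-\tr(Dw\,T_\Sigma)+\Lambda\cdot w=O(|h|^{s+1}).
\end{equation}
Differentiating \eqref{eq:zero} once shows that the pairs $(w_i,\pi_i):=\partial_{\xi_i}\Psi(\xi)$, for $1\le i\le m$, satisfy
\begin{equation}\label{eq:lin0}
\pi_i-\tr(Dw_i\,T_\Sigma)+\Lambda\cdot w_i=0.
\end{equation}
Both equations hold for every $x$. The coefficients $T_\Sigma$ and $\Lambda$ depend on $x$, and they are the same in the two equations.

\smallskip
\noindent\emph{Step 3: eliminating $\Lambda$.}
The matrix $W(x)$ with columns $w_i(x)$ is invertible. Define
\[
\zeta:=W^{-1}w,\qquad \alpha:=Dw-\sum_i\zeta_i\,Dw_i=W\,D\zeta,\qquad f:=\pi-\sum_i\zeta_i\pi_i.
\]
All the graphs are Lagrangian, so $Dw$ and the $Dw_i$ are symmetric, and so is $\alpha$. By $(\mathrm P_s)$, both $\alpha$ and $f$ are $O(|h|^s)$ in every $C^k$ norm. Multiplying \eqref{eq:lin0} by $\zeta_i$, summing over $i$ and subtracting from \eqref{eq:lin} gives
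\begin{equation}\label{eq:rel}
\tr(\alpha\,T_\Sigma)-f=O(|h|^{s+1}).
\end{equation}

This is an approximate relation. We apply Lemma \ref{lem:approx} and Remark \ref{rem:same} at each point of $B'$, working on a slightly larger ball, with
\[
\epsilon=\tfrac12,\qquad A=C|h|^s,\qquad \eta=C|h|^{s+1}.
\]
Since $\cN=0$, we get $\alpha=O(|h|^{s+1/2})$ on $B'$. The same bound follows for $D\zeta=W^{-1}\alpha$, and for $f$ by \eqref{eq:rel}.

Now $w(0)=\Delta_h^n\xi=0$, so $\zeta(0)=0$. Hence $\zeta=O(|h|^{s+1/2})$, and the same is true of $w=W\zeta$ and $\pi=f+\sum_i\zeta_i\pi_i$. This proves \eqref{eq:diff} with $s_0=s+\frac12$.

\smallskip
Thus $(\mathrm P_s)$ holds for all $s$, and $(\xi,x)\mapsto(x,a_\xi(x))$ is a $C^\infty$ foliation chart. Since $z_0$ was arbitrary, the weak unstable foliation is $C^\infty$. Intersecting its tangent bundle with $\ker\vartheta$ shows that $E^u$ is $C^\infty$.
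\end{proof}

\section{Proof of the nondegeneracy condition}

The aim of this section is the following proposition, which does not assume \eqref{eq:lattice}.

\begin{proposition}\label{prop:nondeg}
If $E^s$ is not $C^\infty$, then the flow satisfies the nondegeneracy condition.
\end{proposition}

We first show that the relations define a subbundle which is invariant under both holonomies. If this subbundle is everything, the template is a polynomial. If it is proper and nonzero, its stabilizer defines an elliptic system satisfied by the stable holonomies. In both cases $E^s$ is smooth.

\begin{lemma}[Invariance]\label{lem:invariance}
There are an open dense flow-invariant set $\Omega\subset N$ and a continuous subbundle $\overline\cN\subset\Sym^2(E^u)^*$ over $N$ such that:
\begin{enumerate}
\item on $\Omega$ we have $\overline\cN=\cN$, and for some fixed $K$ this is the space of values at $0$ of $R_K$;
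\item the rank of $\overline\cN$ is $\max_z\dim\cN(z)$;
\item $\overline\cN$ is invariant under $D\phi_t$, $H^s$ and $H^u$;
\item read in any frames of $E^u$, the fibers of $\overline\cN$ lie in a single $\GL_m(\R)$-orbit of subspaces.
\end{enumerate}
Moreover, $\Omega$ contains $W^s(z)$ and $W^u(z)$ for every $z\in\cZ$.
\end{lemma}

\begin{proof}
Let $d=\max_z\dim\cN(z)$. Choose $K$ such that evaluation at $0$ on $R_K(z)$ has rank $d$ for some $z$. The set $\Omega_0$ where this rank is $d$ is open and flow-invariant, so it contains $\cZ$. On $\Omega_0$, the spaces $\cN(z)$ form a continuous bundle.

Let $O$ be the $\GL_m(\R)$-orbit, in the Grassmannian of $\Sym^2(\R^m)^*$, that represents $\cN$ along one dense orbit of the flow. Orbits of real algebraic actions are embedded submanifolds and are open in their closures \cite[Chapter 3]{Zi}. At every point of $\Omega_0$, the space $\cN$ is represented by a point of the closure of $O$. Hence the subset $\Omega\subset\Omega_0$ where it is represented by a point of $O$ is open and flow-invariant. It is nonempty, so it contains $\cZ$.

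Fix $0<\epsilon<2-\beta$. We claim that $\cN$ is locally H\"older of exponent $1-\epsilon$ on $\Omega$. Let $z$ and $z'$ lie in a compact subset of $\Omega$, at a small distance $\delta$ from each other. A unit vector of $\cN(z)$ is the value at $0$ of some $\alpha\in R_K(z)$ of bounded norm. By Lemma \ref{lem:template}(1), the function $f:=\langle\alpha,T\rangle$ is uniformly smooth on the local leaf of $z$.

In a smooth chart, write the local unstable leaves of $z$ and $z'$ as graphs over a common disc. Transfer $\alpha$ and $f$ to the second leaf by keeping their expressions in the coordinates of the disc. The two graphs are $O(\delta)$-close, and $E^u$ and $T$ are Lipschitz. Hence $|\langle\alpha,T\rangle-f|=O(\delta)$ on the second leaf. By Lemma \ref{lem:approx}, our unit vector is within $O(\delta^{1-\epsilon})$ of $\cN(z')$. Both spaces have dimension $d$, so the claim follows.

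Now let $z\in\cZ$ and $z'\in W^s(z)$. Let $t\to\infty$ along a sequence for which $\phi_tz\to z$. Then $\phi_tz'\in\Omega$ for large $t$, so $z'\in\Omega$. By the claim, the spaces $H^s\cN(\phi_tz)$ and $\cN(\phi_tz')$ are at distance $O(e^{-(1-\epsilon)t})$. Both lie in a fixed compact part of the orbit $O$. Hence some $g_t\in\GL(E^u_{\phi_tz'})$ with
\[
\|g_t-I\|=O(e^{-(1-\epsilon)t})
\]
carries the first space to the second. The conjugate $D\phi_t^{-1}\,g_t\,D\phi_t$ carries $H^s_{z,z'}\cN(z)$ to $\cN(z')$. By \eqref{eq:rates}, its distance from the identity is
\[
O\bigl(e^{(\beta-1)t}e^{-(1-\epsilon)t}\bigr)=O\bigl(e^{(\beta-2+\epsilon)t}\bigr),
\]
which tends to $0$. Therefore $H^s_{z,z'}\cN(z)=\cN(z')$. Using $\phi_{-t}$ instead, we obtain in the same way $W^u(z)\subset\Omega$ and $H^u_{z,z'}\cN(z)=\cN(z')$ for $z'\in W^u(z)$.

By density of $\cZ$ and continuity, $H^s_{z,z'}\cN(z)=\cN(z')$ whenever $z$ and $z'$ lie in $\Omega$ and on the same stable leaf. Every strong stable leaf meets $\Omega$, because $\Omega$ is flow-invariant and weak stable leaves are dense. We may therefore define
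\[
\overline\cN(z):=H^s_{z',z}\cN(z')\qquad\text{for any }z'\in W^s(z)\cap\Omega.
\]
This bundle is continuous and satisfies (1), (2) and (4). The invariance in (3) holds for base points in $\cZ$, and hence everywhere.
\end{proof}

\begin{lemma}\label{lem:full}
If $\overline\cN=\Sym^2(E^u)^*$, then $E^s$ is $C^\infty$.
\end{lemma}

\begin{proof}
For $z\in\Omega$, choose relations in $R_K(z)$ whose values at $0$ form a basis. Near $0$, they determine $\sT_z$ as the solution of an invertible linear system with polynomial coefficients. So $\sT_z$ is smooth near $0$, and the tensor $\Xi(z):=\nabla^4\sT_z(0)$ is continuous on $\Omega$.

By Lemma \ref{lem:template}(2), $\Xi$ is flow-invariant. Thus for $t\ge 0$,
\[
|\Xi(z)|\le Ce^{(2\beta-4)t}|\Xi(\phi_{-t}z)|.
\]
By recurrence, $\Xi$ vanishes on $\cZ$, and hence on $\Omega$. For $z\in\cZ$ the whole leaf $W^u(z)$ lies in $\Omega$, so Lemma \ref{lem:template}(3) shows that $\sT_z$ is a polynomial of degree at most $3$. By continuity this holds for all $z$, with bounded coefficients.

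It follows that $E^s$ is uniformly smooth along $W^u$. It is also uniformly smooth along the weak stable leaves, and Lemma \ref{lem:journe} applies.
\end{proof}

Fix a subspace $\cN_0\subset\Sym^2(\R^m)^*$ in the orbit given by Lemma \ref{lem:invariance}(4). Let $G<\GL_m(\R)$ be its stabilizer, $G^\circ$ the identity component of $G$, and $\mathfrak g$ its Lie algebra. Call a frame of $E^u_z$ \emph{adapted} if it identifies $\cN_0$ with $\overline\cN(z)$. The adapted frames form a principal $G$-bundle over $N$, which is preserved by $D\phi_t$, $H^s$ and $H^u$.

\begin{lemma}[Irreducibility]\label{lem:irred}
The group $G^\circ$ acts irreducibly on $\R^m$.
\end{lemma}

\begin{proof}
Suppose that $G^\circ$ preserves a subspace of dimension $l$, with $0<l<m$. The group $G$ is algebraic, so the $G$-orbit of this subspace is finite. Through the adapted frames, this orbit defines a finite covering of $N$, which is trivial over $\widetilde N$. A section gives a continuous subbundle of $E^u$ of rank $l$ over $\widetilde N$. By continuity along orbits and leaves, this subbundle is invariant under $D\phi_t$, $H^s$ and $H^u$.

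By $H^u$-invariance, the subbundle is tangent to a family of parallel $l$-planes in each affine chart $\partial Y-\{\xi\}$. The transition maps are $C^1$ and preserve the subbundle.

Fix $\xi\ne\xi'$. Let $P$ be one of the planes in $\partial Y-\{\xi\}$, not passing through $\xi'$. Since $P$ is connected and tangent to the subbundle, it lies in a single plane $P'$ of the chart $\partial Y-\{\xi'\}$. As $l>0$, the plane $P$ is unbounded and so accumulates at $\xi$. The plane $P'$ is closed in its chart, so $\xi\in P'$.

Thus $P'$ is the plane through $\xi$, and it does not depend on $P$. But the planes $P$ fill a nonempty open subset of $\partial Y$, which cannot lie in one plane of dimension $l<m$.
\end{proof}

\begin{lemma}[Ellipticity]\label{lem:rankone}
If $0\ne\cN_0\ne\Sym^2(\R^m)^*$, then $\mathfrak g$ contains no matrix of rank one.
\end{lemma}

\begin{proof}
Suppose that $X=e\otimes\theta\in\mathfrak g$, with $0\neq e\in\R^m$ and $0\neq\theta\in(\R^m)^*$. Up to sign, $X$ acts on quadratic forms by $XQ=2\,\theta\cdot Q(e,\cdot)$. A direct computation gives
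\begin{equation}\label{eq:square}
\bigl(X^2-\theta(e)X\bigr)Q=2\,Q(e,e)\,\theta^2.
\end{equation}

We claim that $Q(e,e)\ne0$ for some $Q\in\cN_0$. Otherwise, by invariance, every form in $\cN_0$ vanishes at $ge$ for all $g\in G^\circ$. Applying this to $XQ$, with $Q\in\cN_0$, gives
\[
\theta(ge)\,Q(e,ge)=0\qquad(g\in G^\circ).
\]
Both factors are analytic on the connected group $G^\circ$. By Lemma \ref{lem:irred}, the vectors $ge$ span $\R^m$, so the first factor is not identically zero. Hence the second one is, and $Q(e,\cdot)=0$ for all $Q\in\cN_0$. By invariance and irreducibility again, $\cN_0=0$. This contradiction proves the claim.

By \eqref{eq:square}, it follows that $\theta^2\in\cN_0$. The annihilator $\cN_0^\perp\subset\Sym^2\R^m$ is also nonzero and invariant, and the dual representation is irreducible. The same argument, with the roles of $e$ and $\theta$ exchanged, gives $e^2\in\cN_0^\perp$. This contradicts the claim.
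\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nondeg}]
Suppose that the nondegeneracy condition fails, so that $\cN_0\ne0$. We show that $E^s$ is $C^\infty$. By Lemma \ref{lem:full}, we may assume that $\cN_0$ is a proper subspace.

Let $h$ be the weak stable holonomy between two nearby strong unstable discs. Read $h$ in affine coordinates given by adapted frames, chosen in a fixed compact set. By $H^u$-invariance, the coordinate frames are adapted at every point of the discs. The derivative of $h$ is a composition of $H^s$ and $D\phi_t$. Hence $Dh$ takes values in a fixed compact subset of $G$. By Lemma \ref{lem:C1}, $h$ is bounded in $C^{1+\kappa}$, uniformly in the pair of discs.

For $g\in\GL_m(\R)$, let $\Phi(g)$ be the orthogonal projection onto $g\cN_0$. The smooth map $\Phi$ is constant on $G$. At $g\in G$, the kernel of $D\Phi_g$ is $g\mathfrak g$, which contains no matrix of rank one by Lemma \ref{lem:rankone}. For small $v\in\R^m$, put
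\[
h_v(x):=\frac{h(x+v)-h(x)}{|v|},\qquad
A_v(x):=\int_0^1D\Phi_{(1-s)Dh(x)+sDh(x+v)}\,ds.
\]
Then $A_vDh_v=0$. Consequently $h_v$ is a weak solution of
\[
\operatorname{div}\bigl(A_v^*A_v\,Dh_v\bigr)=0.
\]
The coefficients are uniformly bounded in $C^\kappa$. For small $v$ they satisfy the Legendre--Hadamard condition $|A_v(e\otimes\theta)|\ge c_0|e||\theta|$, with $c_0>0$ fixed.

For such systems, the interior Schauder estimates \cite[Chapter 5]{GM} bound a solution in $C^{k+1+\kappa}$ in terms of its supremum, the constant $c_0$, and the $C^{k+\kappa}$ norm of the coefficients. The functions $h_v$ are uniformly bounded, so they are uniformly bounded in $C^{1+\kappa}$ on a smaller disc. Hence $h$ is bounded in $C^{2+\kappa}$ there. The partial derivatives of $h$ solve the same system with $A=D\Phi_{Dh}$. By induction, $h$ is bounded in every $C^k$ norm on a fixed smaller disc, uniformly in the pair of discs.

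Finally, consider the local projection along weak stable leaves onto a fixed strong unstable disc. It is constant along weak stable leaves and, by what we have shown, uniformly smooth along $W^u$. By Lemma \ref{lem:journe} it is a $C^\infty$ submersion. So the weak stable foliation is $C^\infty$, and therefore so is $E^s$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

\begin{proof}[Proof of Theorem \ref{m3}]
If $E^s$ is not $C^\infty$, then the nondegeneracy condition holds by Proposition \ref{prop:nondeg}, and $E^u$ is $C^\infty$ by Proposition \ref{prop:criterion}. A reversing diffeomorphism exchanges $E^s$ and $E^u$. So in the reversible case, smoothness of one bundle implies smoothness of the other.
\end{proof}

\begin{proof}[Proof of Theorem \ref{m2}]
By compactness, after rescaling, the sectional curvatures of $M$ lie in $[-\beta^2,-1]$ for some $\beta<2$. Comparison for Jacobi fields gives \eqref{eq:rates}. The geodesic flow is contact, and it is reversed by the map $v\mapsto-v$.

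If the numbers $J(\gamma)-\int_\gamma F$ do not generate a dense subgroup of $\R$, then \eqref{eq:lattice} holds for some $c\ge0$. By Theorem \ref{m3}, both $E^s$ and $E^u$ are $C^\infty$. By \cite{BFL}, the geodesic flow of $M$ is then smoothly conjugate to that of a negatively curved locally symmetric manifold. By \cite{BCG}, $M$ is itself locally symmetric. A locally symmetric metric of nonconstant negative curvature is not strictly $1/4$-pinched. So $M$ has constant curvature, contrary to our assumption.
\end{proof}

\begin{proof}[Proof of Theorem \ref{m1}]
Suppose that (1) fails. A proper closed subgroup of $\R^2$ is mapped into $\Z$ by some nonzero linear form. Hence there is $(s,t)\ne(0,0)$ with $s\ell(\gamma)+tJ(\gamma)\in\Z$ for all $\gamma$. If $t\ne0$, this contradicts Theorem \ref{m2} for the constant function $F=-s/t$. If $t=0$, all lengths lie in a discrete subgroup of $\R$. This is impossible, because the geodesic flow of $M$ is mixing \cite{FH}.

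For (2), recall that the Liouville measure is the equilibrium state of the H\"older function $-j^u$, whose pressure is zero. Recall also that two H\"older functions with the same equilibrium state are cohomologous up to a constant \cite{FH}. Suppose that the Liouville measure is the equilibrium state of some $F\in C^\infty(SM)$, and let $P(F)$ be the pressure of $F$. Then
\[
J(\gamma)=\int_\gamma\bigl(P(F)-F\bigr)\qquad\text{for every closed orbit }\gamma,
\]
which contradicts Theorem \ref{m2}. The case $F=0$ is the statement about entropy.
\end{proof}

\begin{remark}
The strict inequality $\beta<2$ is used in Lemmas \ref{lem:C1}, \ref{lem:affine}, \ref{lem:template}, \ref{lem:invariance} and \ref{lem:full}. Some such restriction is needed for Lemma \ref{lem:irred}, since the boundary of complex hyperbolic space, where $\beta=2$, carries an invariant contact distribution.
\end{remark}

\end{document}
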